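\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,thmtools,thm-restate,hyperref}

\newtheorem{openproblem}{Open Problem}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\IMM}{\mathrm{IMM}}

\title{Wide Gates Do Not Save Rounds:\\
Lower Bounds for Arithmetic Circuits with Arbitrary Gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study circuits in which a gate applies an arbitrary polynomial, or over the reals an arbitrary smooth function, to $m$ affine combinations of earlier values. With polynomially many gates of arity $m\le n^{\sqrt2-\varepsilon}$, we prove that multiplying $d$ matrices of size $n\times n$ requires depth $\Omega(\min\{\log d,\log\log n\})$. This is optimal for $d\le(\log n)^{O(1)}$. Consequently, massively parallel algorithms with smooth local computation need $\Omega(\log\log n)$ rounds to compute an $n\times n$ determinant or to solve a linear system, even with polynomially many machines that each hold $n^{1.4}$ numbers.

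We also solve a problem of Goldreich and Wigderson on such circuits of unrestricted depth. For every constant $d$, we give an explicit $d$-linear function, with at most $n$ variables in each block, whose AN-complexity is at least $n^{1-O(\sqrt{\log d}/d)}$ over every field. Earlier explicit bounds did not exceed $n^{2/3}$, and no $d$-linear function needs more than $O(n^{1-1/(d+1)})$.

Both proofs use the Euclidean prices of tensors recently introduced by OpenAI.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Many models of parallel computation treat local work as free and limit only the amount of data that one processor can see. In the massively parallel computation (MPC) model~\cite{KSV10,BKS17}, each machine holds $m$ words, processes them in any way it likes, and exchanges words with other machines in rounds. Such an algorithm is a circuit with arbitrary gates of arity $m$, and rounds correspond to depth.

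Lower bounds in this model are scarce. Once $m$ is a fixed power of the input size and there are polynomially many machines, the general lower bounds of Roughgarden, Vassilvitskii, and Wang~\cite{RVW18} give only a constant number of rounds. They also showed that, for Boolean gates, a superconstant bound for a problem in $\mathsf P$ would separate $\mathsf P$ from $\mathsf{NC}^1$.

For numerical problems, it is natural to let words be field elements and gates be polynomials. Over the reals one can allow all smooth functions, as in Abelson's model of distributed computation~\cite{Abe80}. Some regularity is necessary: by Kolmogorov's superposition theorem~\cite{Kol57}, sums and two layers of continuous univariate functions can express every continuous function on a cube.

The basic test case is iterated matrix multiplication,
\[
\IMM_{n,d}(X_1,\dots,X_d)=(X_1X_2\cdots X_d)_{1,1},
\]
where the $X_j$ are $n\times n$ matrices of variables. It is the algebraic counterpart of following a path of length $d$. Multiplying the matrices in pairs takes $O(\log d)$ rounds. In this setting, the lower-bound question for MPC takes the following form.

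\begin{openproblem}\label{op:rounds}
Can polynomially many arbitrary gates of arity $n^{0.99}$ compute $\IMM_{n,d}$ in a depth that does not grow with $d$?
\end{openproblem}

Goldreich and Wigderson~\cite{GW13} arrived at arbitrary gates from another direction. A function is \emph{$d$-linear} if its variables form $d$ blocks, of at most $n$ variables each, and it is linear in every block. Its \emph{AN-complexity} is the least $m$ such that it has a multilinear circuit with at most $m$ arbitrary gates, each of arity at most $m$. Over $\F_2$, such a circuit yields a depth-three Boolean circuit of size $2^{O(m)}$, and they proposed this measure as a step towards strong depth-three lower bounds.

For constant $d$, they showed that every $d$-linear function has AN-complexity $O(n^{d/(d+1)})$ and that this is tight for almost all of them. They asked for explicit hard functions. Bounds based on matrix rigidity~\cite{GW13,GT18} do not go beyond $n^{2/3}$. Goldreich~\cite{Gol22} reached $n^{1-\varepsilon}$ for circuits of depth two and left larger depths open.

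\begin{openproblem}[\cite{GW13,Gol22}]\label{op:an}
Is there, for every $\varepsilon>0$, an explicit $O(1)$-linear function over $\F_2$ with AN-complexity at least $n^{1-\varepsilon}$?
\end{openproblem}

Superpolynomial lower bounds for ordinary arithmetic circuits were proved in November 2026~\cite{Nov26}. They cannot be applied to these problems by simply expanding the gates. One gate of arity $m$ can have about $m^d$ unrelated coefficients in degree $d$, while $\IMM_{n,d}$ has ordinary circuits of size $O(dn^2)$. We therefore need an argument that charges a gate for the number of values it reads and ignores what it does with them.

We give such an argument and settle both problems.

\subsection{Our Results}\label{sec:results}

Our circuits get linear operations for free: each argument of a gate may be any affine combination of input variables and earlier gates. In an \emph{algebraic circuit}, the gates are polynomials over an arbitrary field. In a \emph{smooth circuit}, they are $C^\infty$ real functions, and the output has to be correct only on some nonempty open set of inputs. Section~\ref{sec:circuits} gives the definitions.

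Our main result is a trade-off between depth and the number of gates.

\begin{restatable}{maintheorem}{ThmIMM}\label{thm:imm}
Fix $\varepsilon\in(0,1)$ and let $n$ be sufficiently large. Let $K\ge2$ and $\Delta\ge1$ be integers with
\[
(K+1)^\Delta<\min\{d,(\log n)^{1/3}\}.
\]
Every algebraic or smooth circuit of depth at most $\Delta$ and arity at most $n^{\sqrt2-\varepsilon}$ that computes $\IMM_{n,d}$ has more than
\[
n^{\varepsilon K/(6\sqrt{\log(K+1)})}
\]
gates.
\end{restatable}

Conversely, if $d\le(K+1)^\Delta$, then multiplying the matrices in groups of $K+1$ gives depth $\Delta$ with at most $dn^{K+2}$ ordinary product gates. So, in the range of the theorem, arbitrary gates can lower the exponent by at most a factor of $O_\varepsilon(\sqrt{\log K})$. Taking $K$ to be a large constant answers Open Problem~\ref{op:rounds} in the negative.

\begin{restatable}{maincorollary}{CorRounds}\label{cor:rounds}
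Fix $\varepsilon\in(0,1)$ and $c\ge1$. Consider algebraic or smooth circuits with at most $n^c$ gates of arity at most $n^{\sqrt2-\varepsilon}$.
\begin{enumerate}
\item Computing $\IMM_{n,d}$ requires depth $\Omega(\min\{\log d,\log\log n\})$.
\item Computing the determinant of an $n\times n$ matrix requires depth $\Omega(\log\log n)$.
\item For smooth circuits, computing the solution $M^{-1}b$ of an $n\times n$ linear system requires depth $\Omega(\log\log n)$.
\end{enumerate}
\end{restatable}

\paragraph{Massively parallel algorithms.}
Consider an $r$-round MPC algorithm with $p$ machines, each holding $m$ real numbers. Suppose that, on some open set of inputs, its communication pattern is fixed and its local computations are smooth. It then gives a smooth circuit of arity $m$ and depth at most $r+1$, with at most $(r+1)pm$ gates, so Corollary~\ref{cor:rounds} bounds $r$. Divisions, roots, and pivoting choices that are constant on an open set are all allowed. The memory of a machine may be polynomially larger than a row of the matrix.

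The first bound of the corollary is tight for $d\le(\log n)^{O(1)}$. For the other two, a gap remains between $\log\log n$ and the upper bound $O(\log n)$ that follows from~\cite{Csa76}. We prove nothing about machines that operate on the digits of their words.

\paragraph{Unrestricted depth.}
Our second result solves Open Problem~\ref{op:an}, with a nearly optimal dependence on the degree.

\begin{restatable}{maintheorem}{ThmAN}\label{thm:an}
For every constant $t\equiv2\pmod4$, there is an explicit family of $(t+1)$-linear polynomials $F_{t,n}$, with coefficients in $\{0,1\}$ and at most $n$ variables per block, with the following property. Over every field, if an algebraic circuit of any depth with $s$ gates of arity $m$ computes $F_{t,n}$, then
\[
\max\{s,m\}\ge n^{\,t/(t+3\sqrt{\log(t+1)})-o(1)}.
\]
\end{restatable}

Here \emph{explicit} means that any coefficient can be computed in time polynomial in $\log n$. A multilinear circuit in the sense of~\cite{GW13} is an algebraic circuit, and two multilinear polynomials that agree as functions over $\F_2$ are equal. Hence the theorem bounds AN-complexity. The exponent exceeds $2/3$ already for $t=14$. Multiplying by at most three new variables gives every degree $d\ge3$, with the bound $n^{1-O(\sqrt{\log d}/d)}$.

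\subsection{Related Work}

\paragraph{Round lower bounds.}
Beame, Koutris, and Suciu~\cite{BKS17} proved logarithmic round lower bounds for chain queries, for algorithms whose messages consist of tuples and whose total communication is limited. Many other MPC lower bounds are conditional on the hardness of distinguishing one cycle from two~\cite{GKU19}. Our bounds are unconditional and allow any polynomial number of machines. They restrict messages in a different way, by requiring them to be polynomial or smooth functions.

\paragraph{Bounded-depth arithmetic circuits.}
Nisan and Wigderson~\cite{NW96} studied $\IMM$ by splitting polynomials according to the blocks of variables they use. Limaye, Srinivasan, and Tavenas~\cite{LST25} proved that it has no constant-depth circuits of polynomial size with sum and product gates. We use the same splitting, together with the classical idea of cutting a circuit at a well-chosen gate~\cite{Hya79}.

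\paragraph{Euclidean prices.}
Our measure of complexity is the Euclidean price constructed by OpenAI~\cite{OAI26}. We use it as a black box, in the formulation of Raz~\cite{Raz26}, who applied it to noncommutative circuits. We take two ideas from these works. One is to put the two ends of an identity matrix at antipodal points. The other is to bound the price of a low-rank tensor by assembling it at two auxiliary points. Lemma~\ref{lem:split} extends the second idea to many auxiliary points joined by a shared label. We know~\cite{OAI26} only through~\cite{Raz26}, and tensors like those of Section~\ref{sec:tight} may be implicit in it.

\paragraph{Crossings and universal tensors.}
Anthropic's subexponential algorithm for $3$-SAT~\cite{Ant26} writes a product of two identity matrices as a sum of tensors that have low rank across different cuts. Theorem~\ref{thm:an} uses a sharp version of this decomposition, as given by Gaspers~\cite{Gas26}. Our polynomial $F_{t,n}$ is a higher-order version of the universal tensors of Kaski and Micha{\l}ek~\cite{KM25}.

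\subsection{Proof Overview}

\paragraph{Prices.}
Put each index of a tensor at a point of Euclidean space. The price of the tensor behaves like the cost of building it from wires. A wire that carries one of $n$ values over distance $\ell$ costs $\ell\log n$, and linear operations at a single point are free. A tensor with $t$ indices on the unit sphere can always be built at the origin, so it costs at most $t\log n$. Our hard tensors attain this bound exactly or almost exactly.

\paragraph{Why arbitrary gates can be handled.}
Suppose that a gate combines $K$ of its arguments, which contribute disjoint sets of indices $C_1,\dots,C_K$. The coefficients of the gate are a linear operation at the origin, so they cost nothing. To build the $l$th argument at another point, that point has to know only the name of the gate and one number in $[m]$.

Move this point a small distance $\eta$ in the direction of the sum $y(C_l)$ of the positions in $C_l$. To first order, this saves $\eta\|y(C_l)\|\log n$ and costs $\eta\log m$. The name of the gate is common to all $K$ points, and distributing it costs only $O(\eta\sqrt{\log K}\log s)$. If each $\|y(C_l)\|$ exceeds $\log_n m$ by a constant, the savings grow linearly in $K$ and outweigh this cost.

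\paragraph{Matrix products.}
The tensor of $\IMM_{n,d}$ consists of $d-1$ identity matrices, which we lay along orthogonal diameters of the sphere. Any nonempty set of matrices that avoids $X_1$ and $X_d$ contains exactly one end of at least two of these diameters. Its positions therefore sum to a vector of length at least $\sqrt2$. In a shallow circuit, every contribution to the output passes through a gate that combines many arguments. So the output costs less than $\IMM_{n,d}$.

\paragraph{Unrestricted depth.}
Here each contribution either comes from a gate that combines all the blocks separately, or has low rank across some cut. To approach the exponent $1$, we need a tensor of nearly maximal price in which each block is a single index and every nonempty proper set of positions has a sum of length at least $1$. We build it from the decomposition of crossings, adding four indices at a time.

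\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, take logarithms to base two, and use $\|\cdot\|$ for the Euclidean norm. A \emph{tensor} over a field $\F$ is an array with finitely many indices, each ranging over a finite set. For tensors $P,Q$ with disjoint sets of indices, $P\otimes Q$ is their product. The \emph{rank across} a set $C$ of indices is the rank of the matrix whose rows are indexed by $C$ and whose columns are indexed by the other indices. The \emph{Kronecker power} $T^{\boxtimes\lambda}$ is the product of $\lambda$ copies of $T$, with the copies of each index read as one tuple.

\subsection{Circuits with Arbitrary Gates}\label{sec:circuits}

A circuit of arity $m$ is a sequence of $s$ gates. A \emph{signal} is an affine combination of input variables and gates. Each gate has the form
\[
g=\Phi_g(h_{g,1},\dots,h_{g,m}),
\]
where the $h_{g,i}$ are signals that involve only earlier gates. The outputs are signals. The depth of a signal is the largest depth of a gate occurring in it, or $0$ if there is none. The depth of a gate is one more than the largest depth of its arguments. The depth of the circuit is the largest depth of an output. We assume $s,m\ge1$.

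In an \emph{algebraic circuit}, each $\Phi_g$ is a polynomial over $\F$, and the output must equal the target as a formal polynomial. In a \emph{smooth circuit}, $\F=\R$ and each $\Phi_g$ is a $C^\infty$ function on an open subset of $\R^m$. Such a circuit must be defined and correct on a nonempty open set of inputs, which we call its \emph{domain}. The domain of an algebraic circuit is the whole input space.

Substituting affine forms for the variables does not increase the arity, depth, or number of gates. Our substitutions will always map the origin into the domain.

\subsection{Euclidean Prices}

A \emph{placement} $y$ of a tensor assigns a point $y_j\in\R^D$ to each index $j$. For a set $C$ of indices, let $y(C)=\sum_{j\in C}y_j$. The \emph{mean width} of a finite nonempty set $S\subset\R^D$ is
\[
\delta(S)=\sqrt{2\pi}\;\mathbb E\max_{u\in S}\langle\xi,u\rangle,
\]
where $\xi$ is a standard Gaussian vector. We have $\delta(\{u,v\})=\|u-v\|$. If all points of $S$ have norm at most $\rho$, the usual bound on a maximum of Gaussians gives
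\begin{equation}\label{eq:width}
\delta(S)\le\rho\sqrt{4\pi\ln|S|}\le3\rho\sqrt{\log|S|}.
\end{equation}

A \emph{shared label} of size $q$ on $S$ is the tensor with one index in $[q]$ at each point of $S$, whose entry is $1$ if all indices agree and $0$ otherwise. A \emph{wire} of size $q$ is the $q\times q$ identity matrix with its two indices placed at two points.

\begin{theorem}[{\cite{OAI26}; see~\cite[Section~4.3]{Raz26}}]\label{thm:price}
For every field $\F$ and every $D\ge1$, one can assign a price $H(T;y)\ge0$ to every nonzero tensor $T$ with a placement $y$ in $\R^D$, and the price $-\infty$ to zero tensors, so that the following hold.
\begin{enumerate}
\item[(P1)] The price of a product of placed tensors is the sum of their prices.
\item[(P2)] Indices at the same point may be read as one index, and indices with a single value may be added or removed, without changing the price. Applying a linear map at one point does not increase the price.
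\item[(P3)] A shared label of size $q$ on $S$ has price $\delta(S)\log q$. In particular, a wire of size $q$ between $u$ and $v$ has price $\|u-v\|\log q$.
\item[(P4)] If $T_1,\dots,T_M$ have the same indices and $S$ is the set of points used by $y$, then
\[
H(T_1+\dots+T_M;y)\le\max_iH(T_i;y)+\delta(S)\log M.
\]
\item[(P5)] The price depends on $y$ only through the distances $\|y_i-y_j\|$, and $H(T;\eta y)=\eta H(T;y)$ for $\eta>0$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:move}
If every index of $T$ has $n$ values, then for all placements $y$ and $y'$,
\[
H(T;y')\le H(T;y)+\log n\sum_j\|y_j-y_j'\|.
\]
\end{lemma}
\begin{proof}
For each $j$, multiply by a wire of size $n$ from $y_j$ to $y_j'$, and contract the index $j$ with the end of the wire at $y_j$. The result is $T$ with placement $y'$. Apply (P1)--(P3).
\end{proof}

To estimate distances, we use $\sqrt a\le(1+a)/2$. It gives, for a unit vector $v$ and any $u$,
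\begin{equation}\label{eq:dist}
\|v-u\|\le1-\langle v,u\rangle+\|u\|^2/2.
\end{equation}

\subsection{Decomposing a Crossing}

The \emph{crossing} of size $N$ is the tensor $\mathbf 1[a=b]\cdot\mathbf 1[a'=b']$ with $a,b,a',b'\in[N]$. The next result is needed only for Theorem~\ref{thm:an}.

\begin{theorem}[{\cite[Lemma~15]{Gas26}}]\label{thm:crossing}
Let $N$ be a power of two. Over every field, the crossing of size $N$ is a sum of $(\log N)^{O(1)}$ tensors, each of which has ranks $r$ across $\{a,a'\}$ and $r'$ across $\{a,b'\}$ satisfying $rr'\le N^{2\sqrt2+o(1)}$.
\end{theorem}

\begin{corollary}\label{cor:crossing}
The crossing of any size $N$ is the sum of a tensor of rank at most $N^{\sqrt2+o(1)}$ across $\{a,a'\}$ and a tensor of rank at most $N^{\sqrt2+o(1)}$ across $\{a,b'\}$.
\end{corollary}
\begin{proof}
Round $N$ up to a power of two. Collect the summands with $r\le r'$ into the first tensor and the others into the second. Then restrict all indices to $[N]$.
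\end{proof}

\section{The Price of a Split Tensor}

The following definition describes the tensors produced by gates that combine $K$ arguments. In it, $\gamma$ will name a gate and $i_l$ one of its arguments.

\begin{definition}
Let $C_1,\dots,C_K$ be disjoint nonempty sets of indices of a tensor $X$. We say that $X$ is \emph{$(s,m)$-split along} $C_1,\dots,C_K$ if
\[
X=\sum_{\gamma\in[s]}\ \sum_{i\in[m]^K}R_{\gamma,i}\otimes P_{1,\gamma,i_1}\otimes\dots\otimes P_{K,\gamma,i_K},
\]
where each $P_{l,\gamma,i_l}$ has the indices $C_l$, and each $R_{\gamma,i}$ has the remaining indices (it is a scalar if there are none).
\end{definition}

Put $w_1=1$, and $w_K=3\sqrt{\log(K+1)}$ for $K\ge2$.

\begin{lemma}\label{lem:split}
Let $X$ have $t$ indices with $n\ge2$ values each, placed at unit vectors $y_1,\dots,y_t$. Suppose that $X$ is $(s,m)$-split along $C_1,\dots,C_K$ and that
\[
\Gamma:=\sum_{l=1}^K\bigl(\|y(C_l)\|\log n-\log m\bigr)-w_K\log s>0.
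\]
Then
\[
H(X;y)\le t\log n-\frac{\Gamma^2}{2t\log n}.
\]
\end{lemma}
\begin{proof}
Let $\eta>0$. For each $l$, choose a point $u_l$ of norm $\eta$ with $\langle y(C_l),u_l\rangle=\eta\|y(C_l)\|$. Let $\tilde y$ place the indices in $C_l$ at $u_l$, and all other indices at the origin.

Take a shared label $\gamma$ of size $s$ on $\{0,u_1,\dots,u_K\}$ and, for each $l$, a wire $i_l$ of size $m$ between $0$ and $u_l$. At the origin, map the basis vector $(\gamma,i_1,\dots,i_K)$ to $R_{\gamma,i}$. At $u_l$, map $(\gamma,i_l)$ to $P_{l,\gamma,i_l}$. If several of the $u_l$ coincide, they read the same copy of $\gamma$. These linear maps produce $X$ with the placement $\tilde y$. The set $\{0,u_1,\dots,u_K\}$ has mean width at most $\eta w_K$, by~\eqref{eq:width} for $K\ge2$ and by the two-point formula for $K=1$. Hence (P1)--(P3) give
\[
H(X;\tilde y)\le\eta w_K\log s+\eta K\log m.
\]

By~\eqref{eq:dist},
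\[
\sum_j\|y_j-\tilde y_j\|\le t-\eta\sum_l\|y(C_l)\|+t\eta^2/2.
\]
Lemma~\ref{lem:move} now gives $H(X;y)\le t\log n-\eta\Gamma+(\eta^2/2)\,t\log n$. Take $\eta=\Gamma/(t\log n)$.
\end{proof}

\section{From Circuits to Split Tensors}\label{sec:decompose}

Throughout this section, fix an algebraic or smooth circuit with $s$ gates of arity $m$, whose domain contains the origin. Let $f$ be an output. Suppose that the variables form $d\ge2$ blocks, and write $x_{j,a}$ for the variables of block $j$.

For a signal $h$ and a nonempty set $B\subseteq[d]$, the \emph{component} $h_B$ is the tensor with one index for each block in $B$ and with entries
\[
h_B\bigl((a_j)_{j\in B}\bigr)=\Bigl(\prod_{j\in B}\frac{\partial}{\partial x_{j,a_j}}\Bigr)h\,\Big|_{x=0}.
\]
For a polynomial, this is the coefficient of $\prod_{j\in B}x_{j,a_j}$. We call $f_{[d]}$ the \emph{top component} of $f$. If $|B|\ge2$, affine forms in the variables have zero component, so $h_B$ is a linear combination of the tensors $g_B$ for the gates $g$ occurring in $h$.

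Repeated use of the chain rule and the product rule gives, for every gate $g$,
\begin{equation}\label{eq:chain}
g_B=\sum_{\pi}\ \sum_{i\in[m]^{\pi}}c_{g,\pi,i}\bigotimes_{C\in\pi}(h_{g,i_C})_C.
\end{equation}
Here $\pi$ ranges over the partitions of $B$ into nonempty parts. The scalar $c_{g,\pi,i}$ is the mixed partial derivative of $\Phi_g$ with respect to the arguments $(i_C)_{C\in\pi}$, evaluated at $(h_{g,1}(0),\dots,h_{g,m}(0))$. No division occurs, so~\eqref{eq:chain} holds in every characteristic.

For disjoint nonempty sets $C_1,\dots,C_K\subseteq[d]$, let $V(C_1,\dots,C_K)$ be the space of all tensors
\[
\sum_{g}\sum_{i\in[m]^K}R_{g,i}\otimes(h_{g,i_1})_{C_1}\otimes\dots\otimes(h_{g,i_K})_{C_K},
\]
where the $R_{g,i}$ are arbitrary tensors on the remaining blocks. Similarly, let $W(B)$ be the space of all tensors $\sum_gR_g\otimes g_B$. Both are linear spaces. Elements of $V(C_1,\dots,C_K)$ are $(s,m)$-split along $C_1,\dots,C_K$, and elements of $W(B)$ are $(s,1)$-split along $B$.

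We first treat shallow circuits.

\begin{lemma}\label{lem:shallow}
Suppose that the circuit has depth at most $\Delta$ and that $d>(K+1)^\Delta$. Then $f_{[d]}$ is a sum of at most $(K+1)^d$ tensors, each of which is $(s,m)$-split along $K$ subsets of $\{2,\dots,d-1\}$.
\end{lemma}
\begin{proof}
Let $V$ be the sum of the spaces $V(C_1,\dots,C_K)$ over all tuples of disjoint nonempty subsets of $\{2,\dots,d-1\}$. There are at most $(K+1)^d$ tuples, so it suffices to show that $f_{[d]}\in V$.

We prove the following by induction on $r$: if $h$ is a signal of depth at most $r$ and $|B|>(K+1)^r$, then $R\otimes h_B\in V$ for every tensor $R$ on the blocks outside $B$. The lemma is the case $h=f$, $B=[d]$, $r=\Delta$.

Since $|B|\ge2$, it is enough to consider a gate $g$ of depth at most $r$ in place of $h$. For $r=0$ there are no such gates. For $r\ge1$, multiply~\eqref{eq:chain} by $R$ and consider one term.

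If its partition has at least $K+2$ parts, then some $K$ parts $C_1,\dots,C_K$ contain neither $1$ nor $d$. Absorbing all other factors into $R$ shows that the term lies in $V(C_1,\dots,C_K)$.

Otherwise some part $C$ has size at least $|B|/(K+1)>(K+1)^{r-1}$. The term has the form $R'\otimes(h_{g,i_C})_C$, and $h_{g,i_C}$ has depth at most $r-1$. The induction hypothesis applies.
\end{proof}

Without a bound on the depth, we have the following decomposition.

\begin{lemma}\label{lem:deep}
The tensor $f_{[d]}$ lies in
$\displaystyle V(\{1\},\dots,\{d\})+\sum_{2\le|B|<d}W(B)$.
\end{lemma}
\begin{proof}
It suffices to prove this for $g_{[d]}$ for every gate $g$. We use induction along the order of the gates, and consider a term of~\eqref{eq:chain} with $B=[d]$.

If $\pi$ has one part, the term is a linear combination of top components of earlier gates. If all parts are singletons, it lies in $V(\{1\},\dots,\{d\})$. In the remaining case, some part $C$ satisfies $2\le|C|<d$. Then $(h_{g,i_C})_C$ is a linear combination of components of gates, and the term lies in $W(C)$.
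\end{proof}

\section{Depth Lower Bounds for Matrix Problems}

\subsection{Iterated Matrix Multiplication}

Let $Y_1,\dots,Y_d$ be $n\times n$ matrices of distinct variables, except that $Y_1$ is zero outside its first row and $Y_d$ is zero outside its first column. The variables of $Y_j$ form block $j$. For $j\in[d-1]$, let $a_j$ be the column index of $Y_j$, and let $b_j$ be the row index of $Y_{j+1}$. The top component of $\IMM_{n,d}(Y_1,\dots,Y_d)$ is
\[
T_{n,d}=\prod_{j=1}^{d-1}\mathbf 1[a_j=b_j].
\]
All our depth bounds come from the following statement about this tensor.

\begin{proposition}\label{prop:imm}
Let $\varepsilon\in(0,1)$ and $K\ge2$. Suppose that $d>(K+1)^\Delta$ and
\begin{equation}\label{eq:range}
\varepsilon^2\log n>48\,d^2\sqrt{\log(2d)}.
\end{equation}
If a circuit of depth at most $\Delta$, with $s$ gates of arity $m\le n^{\sqrt2-\varepsilon}$, has an output with top component $T_{n,d}$, then $s>n^{\varepsilon K/(2w_K)}$.
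\end{proposition}
\begin{proof}
Let $e_1,\dots,e_{d-1}$ be the standard basis of $\R^{d-1}$. Place $a_j$ at $e_j$ and $b_j$ at $-e_j$, and call this placement $y$. There are $t=2(d-1)$ indices. The tensor $T_{n,d}$ is a product of $d-1$ wires of length $2$, so (P1) and (P3) give
\[
H(T_{n,d};y)=t\log n.
\]

A block $j\in\{2,\dots,d-1\}$ consists of the indices $b_{j-1}$ and $a_j$. We identify a set of blocks with the set of their indices. For a nonempty $C\subseteq\{2,\dots,d-1\}$, the vector
\[
y(C)=\sum_{j\in C}(e_j-e_{j-1})
\]
has coordinate $1$ at position $\max C$ and coordinate $-1$ at position $\min C-1$. Thus $\|y(C)\|\ge\sqrt2$.

Suppose that $s\le n^{\varepsilon K/(2w_K)}$, and decompose $T_{n,d}$ by Lemma~\ref{lem:shallow}. For every summand, the quantity in Lemma~\ref{lem:split} satisfies
\[
\Gamma\ge\varepsilon K\log n-w_K\log s\ge\tfrac12\varepsilon K\log n.
\]
Since $t<2d$, every summand has price at most $t\log n-\varepsilon^2K^2\log n/(16d)$. By (P4) and~\eqref{eq:width},
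\[
t\log n\le t\log n-\frac{\varepsilon^2K^2\log n}{16d}+3\sqrt{\log(2d)}\cdot d\log(K+1).
\]
As $\log(K+1)\le K^2$, this contradicts~\eqref{eq:range}.
\end{proof}

\ThmIMM*
\begin{proof}
Put $d'=(K+1)^\Delta+1$. Then $d'\le d$ and $d'\le(\log n)^{1/3}+1$, so~\eqref{eq:range} holds for $d'$ once $n$ is large in terms of $\varepsilon$.

Let $e$ be the first standard basis vector of $\F^n$. Choose an input $(X_1^0,\dots,X_d^0)$ in the domain such that $v=X^0_{d'+1}\cdots X^0_d\,e$ is nonzero. For an algebraic circuit, identity matrices will do. For a smooth circuit, such an input exists because the domain is open. Choose $u$ with $u^{\mathsf T}v=1$, and let $Y_1,\dots,Y_{d'}$ be as above. Substitute
\[
X_j=X_j^0+Y_j\quad(j<d'),\qquad
X_{d'}=X^0_{d'}+Y_{d'}\,e\,u^{\mathsf T},\qquad
X_j=X_j^0\quad(j>d').
\]
Near the origin, the output is $e^{\mathsf T}Y_1\cdots Y_{d'}\,e$ plus terms that miss at least one block. Its top component is therefore $T_{n,d'}$. Apply Proposition~\ref{prop:imm}, noting that $2w_K=6\sqrt{\log(K+1)}$.
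\end{proof}

\subsection{Determinants and Linear Systems}

\CorRounds*
\begin{proof}
For the first part, choose a constant $K\ge2$ with $\varepsilon K/(2w_K)\ge c$. By Theorem~\ref{thm:imm}, the depth $\Delta$ satisfies $(K+1)^\Delta\ge\min\{d,(\log n)^{1/3}\}$.

For the other two parts, write $N$ for the dimension of the input matrix, and put $d=\lfloor(\log N)^{1/4}\rfloor$ and $n=\lfloor N/d\rfloor$. For large $N$, the circuit has at most $n^{2c}$ gates of arity at most $n^{\sqrt2-\varepsilon/2}$, and~\eqref{eq:range} holds with $\varepsilon/2$ in place of $\varepsilon$. We will obtain a signal with top component $T_{n,d}$ by an affine substitution. Proposition~\ref{prop:imm}, with a large enough constant $K$, then gives $(K+1)^\Delta\ge d$, and so $\Delta=\Omega(\log\log N)$.

Let $A$ be the block matrix with $Y_j$ in block position $(j,j+1)$ for $j<d$, with $Y_d$ in block position $(d,1)$, and with zeros elsewhere. Pad it with zeros to size $N\times N$. Write $p=\IMM_{n,d}(Y_1,\dots,Y_d)$. The product $Y_1\cdots Y_d$ has $p$ in position $(1,1)$ and zeros elsewhere. Taking the Schur complement onto the first diagonal block gives
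\[
\det(I-A)=1-p,\qquad\bigl((I-A)^{-1}\bigr)_{1,1}=\frac1{1-p}.
\]

For the determinant, choose an invertible matrix $M_0$ in the domain and substitute $M_0(I-A)$. The output becomes $(1-p)\det M_0$. After division by $-\det M_0$, its top component is $T_{n,d}$.

For linear systems, choose $(M_0,b_0)$ in the domain with $b_0\ne0$. Let $Q$ be an invertible matrix whose first column is $M_0^{-1}b_0$. Substitute $M=M_0Q(I-A)Q^{-1}$ and $b=b_0$. Then $Q^{-1}M^{-1}b$ is the first column of $(I-A)^{-1}$. Its first entry $1/(1-p)$ is thus a linear combination of the outputs. Since $1/(1-p)=1+p+p^2+\cdots$ near the origin, its top component is $T_{n,d}$.
\end{proof}

\section{Tensors of Nearly Maximal Price}\label{sec:tight}

We now construct the tensors needed for Theorem~\ref{thm:an}. Fix a field, a dimension $D$, and a price on $\R^D$. In this section, $o(1)$ refers to $q\to\infty$.

\begin{definition}
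Let $y=(y_1,\dots,y_t)$ be a list of unit vectors. It is \emph{separated} if $y([t])=0$ and $\|y(C)\|\ge1$ for every nonempty proper subset $C$ of $[t]$. It is \emph{tight} if there are tensors $T_q\colon[q]^t\to\F$ with $H(T_q;y)\ge(t-o(1))\log q$.
\end{definition}

We start by applying the decomposition of crossings on two levels.

\begin{lemma}\label{lem:four}
The tensor $\prod_{i=0}^3\mathbf 1[a_i=b_i]$, with all indices in $[q]$, is a sum of eight tensors. Each has rank at most $q^{2+o(1)}$ across some set that consists of $a_0$ and one index from each of the pairs $\{a_i,b_i\}$, $i=1,2,3$.
\end{lemma}
\begin{proof}
Apply Corollary~\ref{cor:crossing} to the wires $0,1$, and separately to the wires $2,3$. Multiplying out gives four tensors of the form
\[
\sum_{c,c'\in[N]}P_c\otimes Q_c\otimes P'_{c'}\otimes Q'_{c'},\qquad N=q^{\sqrt2+o(1)}.
\]
Here $P_c$ has the index $a_0$ and one end of wire $1$, and $Q_c$ has the two opposite ends. The tensors $P'_{c'}$ and $Q'_{c'}$ divide the wires $2,3$ in the same way.

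Such a tensor is the image of a crossing of size $N$ under the linear maps $a\mapsto P_a$, $b\mapsto Q_b$, $a'\mapsto P'_{a'}$, and $b'\mapsto Q'_{b'}$. By Corollary~\ref{cor:crossing} again, it is a sum of two tensors of rank at most $N^{\sqrt2+o(1)}=q^{2+o(1)}$. For one, the rank is taken across the indices of $P$ and $P'$. For the other, it is taken across those of $P$ and $Q'$.
\end{proof}

The next lemma adds four vectors to a list and preserves both properties.

\begin{lemma}\label{lem:extend}
Let $y=(y_1,\dots,y_t)$ be separated and tight. Let $e_1,e_2,e_3$ be orthonormal vectors orthogonal to all $y_j$, and put $z=(y_t-e_1-e_2-e_3)/2$. Then
\[
y'=(y_1,\dots,y_{t-1},e_1,e_2,e_3,z,z)
\]
is separated and tight.
\end{lemma}
\begin{proof}
The vector $z$ has norm $1$, and the vectors of $y'$ sum to $y([t])=0$.

\emph{Separation.} Consider a nonempty proper sublist of $y'$. Its complement has the opposite sum, so we may assume that it contains at most one copy of $z$. Let $C\subseteq[t-1]$ be the set of old vectors in it.

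If it contains no copy of $z$, its sum is $y(C)+\sum_{i\in J}e_i$, where $C$ and $J$ are not both empty. This vector has norm at least $1$. If it contains one copy, its sum is
\[
y(C)+\tfrac12y_t\pm\tfrac12e_1\pm\tfrac12e_2\pm\tfrac12e_3.
\]
Either $C$ is empty or $\|y(C)\|\ge1$, and in both cases $\|y(C)+y_t/2\|\ge1/2$. So the squared norm of the sum is at least $1/4+3/4=1$.

\emph{Tightness.} Let the tensors $T_q$ witness that $y$ is tight. Let $Z$ be the product of $T_q$ with three wires of size $q$, the $i$th of which joins $e_i$ to $-e_i$. Its price is at least $(t+6-o(1))\log q$.

View $T_q$ as a linear map from its last index to its first $t-1$ indices. Then $Z$ is obtained from the tensor of Lemma~\ref{lem:four} by applying this map to $a_0$, with $b_0$ becoming the index at $y_t$. Apply the map to the eight summands of that lemma, and divide each rank decomposition into groups of at most $q^2$ terms. This writes $Z$ as a sum of $q^{o(1)}$ tensors of the form
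\[
Z'=\sum_{c\in[q]^2}P_c\otimes Q_c.
\]
For some signs $\sigma_i$, the indices of $P_c$ lie at $y_1,\dots,y_{t-1}$ and at the three points $\sigma_ie_i$. Those of $Q_c$ lie at $y_t$ and at the points $-\sigma_ie_i$. By (P4), one such $Z'$ has price at least $(t+6-o(1))\log q$. Reflecting $e_i$ fixes all $y_j$, so by (P5) we may assume that every $\sigma_i$ is $1$.

Define $T'_q$ by $T'_q(\,\cdot\,,c)=P_c$. It has $t+4$ indices in $[q]$, the last two of which form $c$. Fix $\eta\in(0,1)$. Let $y^\eta$ be the placement that agrees with $y'$, except that it puts the last two indices at $\eta z$.

We can recover $Z'$ from $T'_q$ by applying the map $c\mapsto Q_c$ at $\eta z$, and then moving the four resulting indices to $y_t,-e_1,-e_2,-e_3$. These four unit vectors sum to $2z$. By~\eqref{eq:dist}, the total distance moved is at most $4-2\eta+2\eta^2$. Hence (P2) and Lemma~\ref{lem:move} give
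\[
H(T'_q;y^\eta)\ge\bigl(t+2+2\eta-2\eta^2-o(1)\bigr)\log q.
\]
On the other hand, $y^\eta$ is obtained from $\eta y'$ by moving $t+2$ indices a distance of $1-\eta$ each. By Lemma~\ref{lem:move} and (P5),
\[
H(T'_q;y^\eta)\le\eta H(T'_q;y')+(t+2)(1-\eta)\log q.
\]
Combining the two bounds and dividing by $\eta\log q$, we get
\[
\liminf_{q\to\infty}\frac{H(T'_q;y')}{\log q}\ge t+4-2\eta.
\]
The tensors $T'_q$ do not depend on $\eta$. Letting $\eta\to0$ shows that $y'$ is tight.
\end{proof}

\begin{proposition}\label{prop:tight}
For every $t\equiv2\pmod4$, there is a separated and tight list of $t$ unit vectors in $\R^t$.
\end{proposition}
\begin{proof}
For a unit vector $e$, the list $(e,-e)$ is separated, and a wire shows that it is tight. Apply Lemma~\ref{lem:extend} $(t-2)/4$ times. This uses $1+3(t-2)/4\le t$ dimensions.
\end{proof}

\section{A Nearly Optimal Bound on AN-Complexity}

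We do not need to know the tensors of Proposition~\ref{prop:tight} explicitly. Instead, we use one polynomial that contains the Kronecker powers of all small tensors.

Fix $t\equiv2\pmod4$. For large $n$, let
\[
q=\lfloor\log\log n\rfloor,\qquad\lambda=\lfloor\log n/\log q\rfloor,\qquad N=q^\lambda,
\]
so that $n/q\le N\le n$. For an array $a\in[q]^{t\times\lambda}$, let $a_1,\dots,a_t\in[q]^\lambda$ be its rows, and let $\theta(a)$ be the multiset of its columns. Define
\[
F_{t,n}=\sum_{a\in[q]^{t\times\lambda}}z_{\theta(a)}\,x_{1,a_1}\cdots x_{t,a_t}.
\]
Each of the first $t$ blocks has $N\le n$ variables. The number of variables $z_\theta$ is at most $(\lambda+1)^{q^t}=n^{o(1)}$. Computing a coefficient amounts to counting the columns of $a$, so the family is explicit.

\ThmAN*
\begin{proof}
Fix a constant $\mu$ with $0<\mu<t/(t+w_t)$. Suppose that, for infinitely many $n$, the polynomial $F_{t,n}$ has a circuit with $s,m\le n^\mu$. We derive a contradiction.

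Let $y$ be the list from Proposition~\ref{prop:tight}, and let the tensors $T_q$ witness that it is tight. Substitute the constant $\prod_{c\in\theta}T_q(c)$ for each $z_\theta$, counting the columns $c$ with multiplicity. The resulting circuit has $t$ blocks of variables, and its top component is $T=T_q^{\boxtimes\lambda}$. Since $q\to\infty$, (P1) and (P2) give
\begin{equation}\label{eq:lower}
H(T;y)=\lambda H(T_q;y)\ge(t-o(1))\log N.
\end{equation}

By Lemma~\ref{lem:deep}, $T$ is a sum of at most $2^t$ tensors, one from each space in that lemma. We apply Lemma~\ref{lem:split} to each of them. A tensor in $W(B)$ is $(s,1)$-split along $B$. As $y$ is separated and $w_1=1$, it has
\[
\Gamma\ge\log N-\mu\log n.
\]
A tensor in $V(\{1\},\dots,\{t\})$ is $(s,m)$-split along $t$ singletons, so it has
\[
\Gamma\ge t\log N-(t+w_t)\mu\log n.
\]
We have $\log N=(1-o(1))\log n$. By the choice of $\mu$, both lower bounds exceed $\beta\log N$ for some constant $\beta>0$ and all large $n$. Lemma~\ref{lem:split}, (P4), and~\eqref{eq:width} now give
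\[
H(T;y)\le\Bigl(t-\frac{\beta^2}{2t}\Bigr)\log N+3t\sqrt{\log t}.
\]
For large $n$, this contradicts~\eqref{eq:lower}.
\end{proof}

\end{document}
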